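\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\T}{\mathsf{T}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\cost}{cost}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\adj}{adj}
\newcommand{\opt}{\mathrm{opt}}

\title{On the Complexity of Approximate Nonnegative Matrix Factorization}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This article concerns nonnegative matrix factorization (NMF), viewed as the problem of fitting a cone with $k$ nonnegative generators to $n$ points in $\R^d$. We determine, up to a constant factor, the exponent of the input size in the time needed to approximate it. Using a dimension reduction argument of Varadarajan and Xiao, we give a deterministic $(1+\epsilon)$-approximation algorithm that runs in time $2^{\poly(k/\epsilon)}(nd)^{O(k^2)}\poly(L)$, where $L$ is the length of the input. The exponent does not depend on $\epsilon$, and has the same order as in Moitra's algorithm for exact factorization. The algorithm handles both the Frobenius objective and the robust $L_{2,1}$ objective. We also show that, under the Exponential Time Hypothesis, time $f(k)L^{o(k^2)}$ does not suffice for any approximation factor, or even for deciding whether the nonnegative rank is $k$. This closes the gap between the exponent $\Omega(k)$ of Arora, Ge, Kannan and Moitra and the exponent $O(k^2)$ of Moitra.
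\end{abstract}

\section{Introduction}

An instance of nonnegative matrix factorization consists of an $n\times d$ matrix $A$ and an integer $k$. We look for entrywise nonnegative matrices $U\in\R^{n\times k}$ and $V\in\R^{k\times d}$ whose product is close to $A$. It is convenient to regard this as a shape fitting problem. The rows $p_1,\dots,p_n$ of $A$ are points in $\R^d$, and a shape is a cone $\cone(V)=\{uV: u\ge 0\}$ generated by $k$ nonnegative vectors. Once $V$ is fixed, the best choice of $U$ sends each point to its nearest point in the cone. The goal is therefore to minimize $\sum_i \dist(p_i,\cone(V))^z$, where $\dist$ is the Euclidean distance.

When $z=2$ this is the usual objective $\|A-UV\|_F^2$, popularized by Lee and Seung~\cite{LS}. When $z=1$ it is the robust, or $L_{2,1}$, objective~\cite{KDH}. For either choice, the optimum is zero exactly when the \emph{nonnegative rank} of $A$ is at most $k$. Deciding this is the \emph{exact} problem, which also governs the extension complexity of polytopes~\cite{Yan}. An algorithm with any multiplicative guarantee must in particular solve the exact problem.

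Vavasis~\cite{Vav} showed that the exact problem is NP-hard when $k$ is part of the input. Arora, Ge, Kannan and Moitra~\cite{AGKM} gave the first polynomial time algorithm for every fixed $k$, with exponent $O(k^22^k)$. They also showed that the exponent cannot be $o(k)$ under the Exponential Time Hypothesis (ETH). Moitra~\cite{Moi} lowered the exponent to $O(k^2)$. To our knowledge, the gap between $k$ and $k^2$ has been open since then.

For the approximate problem with $z=2$, the paper~\cite{AGKM} has an additive guarantee. If some factorization has error at most $\delta\|A\|_F$, their algorithm finds one with error $O(\delta^{1/2}k^{1/4})\|A\|_F$. For relative error, the closest work that we know is that of Razenshteyn, Song and Woodruff~\cite{RSW}, who include NMF among the applications of their ``guess the sketch'' method. That method treats the entries of a sketch of one factor as real unknowns, and calls a solver for polynomial inequalities. There are at least on the order of $k^2/\epsilon$ unknowns, and their number appears in the exponent of the input size. We are not aware of an earlier approximation scheme for $z=1$.

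Varadarajan and Xiao~\cite{VX} studied a different question, namely the total sensitivity of fitting points, lines and flats. Their main observation is that one may project the input onto a well-fitting shape. The residuals of this projection can be charged to the optimal cost. The projected points lie in a subspace of small dimension, where one can afford a method that depends badly on the dimension. Their conclusion, a small total sensitivity, is false for cones. Take $n$ points on a small circle that is centered at $(1,1,1)$ and orthogonal to that vector. For each of them, some cone with three nonnegative generators misses that point and contains all the others, so every point has sensitivity $1$. We will see that their decomposition is nevertheless what is needed for NMF.

\subsection{Our Results}

We show that the exponent of relative-error NMF is $\Theta(k^2)$, for every accuracy.

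For each fixed rational $z\in[1,2]$, we give a deterministic $(1+\epsilon)$-approximation algorithm with running time
\[
2^{\poly(k/\epsilon)}\,(nd)^{O(k^2)}\,\poly(L),
\]
where $L$ is the length of the input (Theorem~\ref{thm:alg}). The constant in the exponent is absolute. Thus, as far as the order of the exponent is concerned, approximating an arbitrary matrix is no harder than factoring one exactly.

It is natural to ask whether $k^2$ can be lowered to $k$. We show that under ETH it cannot be lowered at all, even for the exact problem on matrices of rank $k$ (Theorem~\ref{thm:lower}). Hence the exponents of Moitra's algorithm and of ours are both optimal up to a constant factor. We make no attempt to match the constants, or to optimize the polynomial in $2^{\poly(k/\epsilon)}$.

We outline the algorithm. A nearly optimal $V$ is determined by $k$ linear combinations of the rows of $A$, together with a $k\times k$ matrix. These combinations have $kd$ entries, far too many to treat as unknowns. Following the template of~\cite{VX}, we proceed in three steps.
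\begin{enumerate}
\item Project the points onto a well-fitting subspace of dimension at most $k$. This writes $A=A'+R$.
\item The residual $R$ is charged to the optimal cost, so its contribution to the $k$ combinations is needed only approximately. Enumerate it from a net whose size is independent of $n$ and $d$.
\item The contribution of $A'$ may be arbitrarily large compared to the optimal cost, and is needed with unbounded precision. But it lies in a $k$-dimensional subspace, so it has only $k^2$ real parameters. Search for these by real algebraic geometry.
\end{enumerate}

The difference from~\cite{RSW} is that all the parameters whose number grows with $1/\epsilon$ belong to the second step, and never reach the solver. The third step uses the piecewise rational form of the factors, in the manner of~\cite{AGKM,Moi,RSW}. A similar enumeration of sign conditions solves projective clustering exactly in fixed dimension~\cite{BFG}. Treating a projection and its residual separately is also the theme of~\cite{FL,FSS,SW}.

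The lower bound of~\cite{AGKM} spends a constant number of dimensions on each choice from a long list of numbers. Ours encodes $t^2$ such choices in $O(t)$ dimensions, with one choice in each entry of a $t\times t$ block of a change-of-basis matrix. A single inner product constraint forces a whole row of $t$ entries to take values from their lists.

\medskip\noindent\textbf{Organization of this paper:} Section~2 fixes notation and records the known results that we use. Section~3 contains the dimension reduction, which brings the number of real unknowns down to $2k^2$. Section~4 turns it into the approximation algorithm. Section~5, which can be read independently of Sections~3 and~4, shows that the exponent is tight.

\section{Preliminaries}

Inequalities between vectors or matrices are entrywise. We write $|x|$ for the Euclidean length, $\|M\|_2$ for the spectral norm, and $M_{i\cdot}$ and $M_{\cdot j}$ for the $i$-th row and $j$-th column of $M$. We work in the Turing model. The number $L$ is the length of the dense binary encoding of $A$, so $L\ge nd$.

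\begin{definition}[Cost of a factorization]
Let $A\in\Q^{n\times d}$ have rows $p_1,\dots,p_n$, and let $z\in[1,2]$ be a fixed rational. For a nonnegative $V\in\R^{k\times d}$, put
\[
\cost(V)=\sum_{i=1}^n \dist(p_i,\cone(V))^z,\qquad \opt=\min_{V\ge0}\cost(V).
\]
\end{definition}

The minimum is attained. Indeed, we may take the rows of $V$ in the unit simplex, and then $\|uV\|_1=\|u\|_1$ for $u\ge0$, so only a compact set of pairs $(U,V)$ matters. By appending zero rows we assume $n\ge k$. We also assume that $1/\epsilon$ is an integer. An exact factorization of a rational matrix may require irrational entries~\cite{CKMSW}, so our algorithm outputs real algebraic numbers.

A \emph{cell} of a finite family of polynomials is a nonempty set obtained by prescribing the sign ($+$, $0$ or $-$) of each polynomial in the family.

\begin{theorem}[Cells and their projections {\cite[Chapters 13 and 14]{BPR}}]\label{thm:bpr}
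Consider $s$ polynomials in $\ell$ variables, of degree at most $e\ge2$, with integer coefficients of at most $b$ bits.
\begin{enumerate}
\item In time $(se)^{O(\ell)}\poly(b)$ one can list all cells, together with a real algebraic point in each.
\item The projection of a union of cells onto a coordinate axis is a finite union of intervals. Each finite endpoint is a root of a nonzero integer polynomial with coefficients of $be^{O(\ell)}$ bits. In particular, a nonzero endpoint has absolute value at least $2^{-be^{O(\ell)}}$.
\end{enumerate}
\end{theorem}

The next lemma is the standard description of nonnegative least squares. Let $T$ be a real matrix with $k$ columns, and let $y$ be a column vector of the same height. For $S\subseteq[k]$, let $T_S$ consist of the columns in $S$, and put
\[
\delta_S=\det(T_S^\T T_S),\qquad \nu_S=\adj(T_S^\T T_S)\,T_S^\T y .
\]
We pad $\nu_S$ with zeros to a vector in $\R^k$, and set $\delta_\emptyset=1$ and $\nu_\emptyset=0$. Call $S$ \emph{valid} for $(T,y)$ if
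\begin{equation}\label{eq:valid}
\delta_S>0,\qquad \nu_S\ge0,\qquad T^\T(T\nu_S-\delta_Sy)\ge0 .
\end{equation}
Over all $S$, these conditions involve $(2k+1)2^k$ polynomials of degree $O(k)$ in the entries of $T$ and $y$.

\begin{lemma}[Nonnegative least squares is piecewise rational]\label{lem:nnls}
Some set is valid for $(T,y)$. For every valid $S$, the vector $\nu_S/\delta_S$ minimizes $|y-Tv|$ over $v\ge0$.
\end{lemma}
\begin{proof}
A vector $v\ge0$ is a minimizer exactly when $T^\T(Tv-y)$ is nonnegative and vanishes on the support of $v$. If $\delta_S>0$, then $\nu_S/\delta_S$ solves the normal equations on $S$. This proves the second claim. For the first, take a minimizer with minimal support $S$. By Carath\'eodory's theorem for cones, $T_S$ has independent columns. The minimizer satisfies the normal equations on $S$, so it equals $\nu_S/\delta_S$, and $S$ is valid.
\end{proof}

Our lower bound rests on the following well-known consequence of the sparsification lemma and the textbook reduction from 3-SAT.

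\begin{theorem}[Hardness of subset sum, a consequence of~\cite{IPZ}]\label{thm:ss}
Under ETH there is a constant $c_0>0$ such that subset sum, on $m$ positive integers of $O(m)$ bits each, cannot be solved in time $O(2^{c_0m})$.
\end{theorem}

\section{Bounding the Number of Unknowns via Dimension Reduction}

In this section we show that a nearly optimal $V$ is described by $2k^2$ real numbers and one member of a short list. We start with the subspace onto which the points are projected. Its residuals are bounded point by point in terms of those of an optimal cone. The proof is the weighted maximum volume argument of Chierichetti et al.~\cite{CGKLPW}.

\begin{lemma}[A subspace that is nearly as good for every point]\label{lem:proj}
Let $V\in\R^{k\times d}$, and let $\rho_1,\dots,\rho_n$ be positive numbers with $\rho_i\ge\dist(p_i,\cone(V))$. There is a subspace $G$, spanned by at most $k$ rows of $A$, such that $\dist(p_i,G)\le(k+1)\rho_i$ for all $i$.
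\end{lemma}
\begin{proof}
Let $b_i$ be the point of $\cone(V)$ nearest to $p_i$. The vectors $b_i/\rho_i$ span a space of dimension at most $k$. Among them choose a basis $\{b_s/\rho_s:s\in S\}$ of that space with maximum volume, and let $G$ be the span of $\{p_s:s\in S\}$. By Cramer's rule, $b_i/\rho_i=\sum_{s\in S}c_sb_s/\rho_s$ with all $|c_s|\le1$. Hence
\[
\Big|p_i-\sum_{s\in S}c_s\frac{\rho_i}{\rho_s}p_s\Big|
\le|p_i-b_i|+\sum_{s\in S}\frac{\rho_i}{\rho_s}|p_s-b_s|\le(k+1)\rho_i.\qedhere
\]
\end{proof}

The residuals span a space of large dimension. However, their bounded linear combinations have a small net. The greedy choice of rows below is a deterministic form of length-squared sampling~\cite{FKV,DRVW}.

\begin{lemma}[A net whose size is independent of $n$ and $d$]\label{lem:net}
Given a rational $n\times d$ matrix $M$ and a rational $\eta\in(0,1)$, one can compute a set $\mathcal N\subset\Q^d$ of size $2^{\poly(1/\eta)}$ with the following property. For every row vector $\gamma\in\R^n$ with $|\gamma|\le1$, some member of $\mathcal N$ is within distance $\eta\|M\|_F$ of $\gamma M$. The time per member is polynomial in $1/\eta$ and the length of the input.
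\end{lemma}
\begin{proof}
If $M=0$, take $\mathcal N=\{0\}$. Otherwise let $h=\lceil16/\eta^4\rceil$. Start with the subspace $W=\{0\}$, and let $E$ always denote $M$ with its rows projected onto $W^\perp$. For $h$ steps, or until $E=0$, add to $W$ the row of $M$ that decreases $\|E\|_F^2$ the most.

If $E_{i\cdot}\neq0$, adding row $i$ decreases $\|E\|_F^2$ by $|EE_{i\cdot}^\T|^2/|E_{i\cdot}|^2$. The average of this quantity, with weights $|E_{i\cdot}|^2/\|E\|_F^2$, is
\[
\frac{\|EE^\T\|_F^2}{\|E\|_F^2}\ge\frac{\|E\|_2^4}{\|M\|_F^2}.
\]
The norm $\|E\|_2$ never increases. If it exceeded $\frac\eta2\|M\|_F$ at the end, the total decrease would exceed $h\eta^4\|M\|_F^2/16\ge\|M\|_F^2$, which is impossible. So $\gamma M$ is within distance $\frac\eta2\|M\|_F$ of its projection onto $W$.

Compute a rational orthogonal basis of $W$ whose vectors have lengths between $\frac12\|M\|_F$ and $\|M\|_F$. The projection of $\gamma M$ has length at most $\|M\|_F$, so its coefficients in this basis lie in $[-2,2]$. Let $\mathcal N$ contain all vectors whose coefficients are multiples of $1/h$ in $[-2,2]$. Then $|\mathcal N|\le(4h+1)^h$, and rounding the coefficients moves the projection by at most $\|M\|_F/(2\sqrt h)\le\frac\eta2\|M\|_F$. Since $W$ is always spanned by rows of $M$, all numbers have polynomial length.
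\end{proof}

We also need to know that an error in the target of a convex regression has little effect.

\begin{lemma}[Projecting a perturbed point]\label{lem:stable}
Let $K$ be a closed convex set in a Euclidean space, and let $\tilde x$ be the point of $K$ nearest to $\tilde y$. For every $y$ and every $x\in K$, we have $|y-\tilde x|^2\le|y-x|^2+|y-\tilde y|^2$.
\end{lemma}
\begin{proof}
By convexity, $\langle\tilde y-\tilde x,x-\tilde x\rangle\le0$. Therefore
\[
|y-\tilde x|^2-|y-x|^2=2\langle y-\tilde x,x-\tilde x\rangle-|x-\tilde x|^2
\le2\langle y-\tilde y,x-\tilde x\rangle-|x-\tilde x|^2\le|y-\tilde y|^2.\qedhere
\]
\end{proof}

\begin{theorem}[Dimension reduction, describing a good cone by $2k^2$ real numbers]\label{thm:dimred}
In time $n^{O(k)}2^{\poly(k/\epsilon)}\poly(L)$ one can compute a list of $n^{O(k)}2^{\poly(k/\epsilon)}$ pairs $(B,N)$ of rational $k\times d$ matrices, each of length $\poly(L,k,1/\epsilon)$, with the following property. For some pair in the list and some $T,Z\in\R^{k\times k}$, every minimizer $V$ of
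\begin{equation}\label{eq:small}
\min_{V\ge0}\ \|ZB+N-TV\|_F
\end{equation}
satisfies $\cost(V)\le(1+\epsilon)^2\opt$.
\end{theorem}
\begin{proof}
We first describe the list. For each set of at most $k$ rows of $A$, let $G$ be their span, and let $B$ be these rows, padded with zero rows. Write $A=A'+R$, where the rows of $A'$ are the projections of the points onto $G$. Put $r_i=|R_{i\cdot}|$. For each $i$ with $r_i>0$, compute a rational $\omega_i$ with
\[
r_i^{z/2-1}\le\omega_i\le2r_i^{z/2-1},
\]
and put $\omega_i=0$ if $r_i=0$. Let $M$ have rows $\omega_iR_{i\cdot}$. Apply Lemma~\ref{lem:net} to $M$ with $\eta=\epsilon/(2(k+1)^3)$. Include $(B,N)$ in the list for every $k\times d$ matrix $N$ whose rows belong to $(k+1)\mathcal N$. The bounds on size and time are immediate.

Let $(U^*,V^*)$ be an optimal factorization with nonnegative factors, and suppose first that $\opt>0$. Choose positive numbers $\rho_i\ge|p_i-U^*_{i\cdot}V^*|$ such that $\Phi:=\sum_i\rho_i^z\le(1+\epsilon)\opt$. Consider the subspace $G$ that Lemma~\ref{lem:proj} gives for $V^*$ and these numbers, so that $r_i\le(k+1)\rho_i$. Let $D$ be the diagonal matrix with entries $\rho_i^{z/2-1}$. Then
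\begin{equation}\label{eq:weighted}
\|D(A-U^*V^*)\|_F^2\le\Phi .
\end{equation}
Factor $DU^*=QT$, where $Q\in\R^{n\times k}$ has orthonormal columns and $T\in\R^{k\times k}$. For every $V$,
\begin{equation}\label{eq:pyth}
\|D(A-U^*V)\|_F^2=\|Q^\T DA-TV\|_F^2+\|(I-QQ^\T)DA\|_F^2,
\end{equation}
and the last term does not depend on $V$.

We now approximate $Q^\T DA=Q^\T DA'+Q^\T DR$. The rows of the first term lie in $G$, so it equals $ZB$ for some $Z\in\R^{k\times k}$. For the second term, recall that $z/2-1\le0$. Whenever $r_i>0$, we thus have
\[
D_{ii}\le\big(r_i/(k+1)\big)^{z/2-1}\le(k+1)\,\omega_i .
\]
Hence $DR=D'M$ for a diagonal $D'$ with $\|D'\|_2\le k+1$. Each row of $Q^\T DR$ is therefore of the form $(k+1)\gamma M$ with $|\gamma|\le1$. The residuals are charged to the optimum through
\[
\|M\|_F^2\le4\sum_ir_i^z\le4(k+1)^2\Phi .
\]
By Lemma~\ref{lem:net}, the list contains a pair $(B,N)$ with
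\begin{equation}\label{eq:err}
\|Q^\T DA-(ZB+N)\|_F^2\le k(k+1)^2\eta^2\|M\|_F^2\le\epsilon\Phi .
\end{equation}

Let $V$ be a minimizer of \eqref{eq:small}. Apply Lemma~\ref{lem:stable} to the cone $K=\{TV':V'\ge0\}$, with $y=Q^\T DA$, $\tilde y=ZB+N$ and $x=TV^*$. Together with \eqref{eq:weighted}, \eqref{eq:pyth} and \eqref{eq:err}, it gives
\[
\|D(A-U^*V)\|_F^2\le\|D(A-U^*V^*)\|_F^2+\epsilon\Phi\le(1+\epsilon)\Phi .
\]
We pass from weighted squares to $z$-th powers by the inequality that underlies iteratively reweighted least squares. Since $x\mapsto x^{z/2}$ is concave, $x^{z/2}\le\rho^z+\frac z2\rho^{z-2}(x-\rho^2)$ for all $x\ge0$ and $\rho>0$. Summing over the points,
\[
\cost(V)\le\sum_i|p_i-U^*_{i\cdot}V|^z
\le\Phi+\frac z2\big(\|D(A-U^*V)\|_F^2-\Phi\big)\le(1+\epsilon)\Phi\le(1+\epsilon)^2\opt .
\]

Finally, suppose $\opt=0$. Then $A$ has rank at most $k$, so for some choice of rows we have $R=0$ and $N=0$. Take $D=I$, and define $Q$, $T$ and $Z$ as above. Then $ZB=Q^\T A=TV^*$. Every minimizer of \eqref{eq:small} has $TV=TV^*$, and so $U^*V=QTV=A$.
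\end{proof}

\section{Approximate Nonnegative Matrix Factorization}

It remains to search over $T$ and $Z$. This is the step whose cost depends badly on the number of unknowns, and Theorem~\ref{thm:dimred} makes it affordable.

\begin{theorem}[Approximation scheme for NMF]\label{thm:alg}
Fix a rational $z\in[1,2]$. There is a deterministic algorithm that, given $A\in\Q^{n\times d}$, $k$ and $\epsilon$, computes nonnegative matrices $U\in\R^{n\times k}$ and $V\in\R^{k\times d}$ with real algebraic entries such that
\[
\sum_i|p_i-U_{i\cdot}V|^z\le(1+\epsilon)\,\opt .
\]
Its running time is $2^{\poly(k/\epsilon)}(nd)^{O(k^2)}\poly(L)$.
\end{theorem}
\begin{proof}
Fix a pair $(B,N)$ from the list of Theorem~\ref{thm:dimred}, and regard $\theta=(T,Z)\in\R^{2k^2}$ as a vector of unknowns. Fix also an order on the subsets of $[k]$.

\emph{The factor $V$.} Problem \eqref{eq:small} splits over the columns. Let $V(\theta)$ be the minimizer whose $j$-th column is given by the first valid set for $(T,(ZB+N)_{\cdot j})$, as in Lemma~\ref{lem:nnls}. Let $\mathcal P$ be the family of polynomials in $\theta$ that occur in \eqref{eq:valid} for these $d$ problems. On a cell $\Gamma$ of $\mathcal P$, the first valid set of every column is constant. The denominators $\delta_S$ depend only on $T$, so there are at most $2^k$ of them. Multiply $V(\theta)$ by the product of those that are positive on $\Gamma$. The result is a matrix $V_\Gamma(\theta)$ of polynomials of degree $2^{O(k)}$. For $\theta\in\Gamma$ it is nonnegative and generates the same cone as $V(\theta)$.

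\emph{The factor $U$.} Apply Lemma~\ref{lem:nnls} again, this time to $(V_\Gamma(\theta)^\T,p_i^\T)$ for each $i$. Write $\delta'_S$ and $\nu'_{i,S}$ for the resulting polynomials in $\theta$. Let $\mathcal P_\Gamma$ consist of $\mathcal P$ and the polynomials in \eqref{eq:valid} for these $n$ problems. On a cell of $\mathcal P_\Gamma$ inside $\Gamma$, each point $p_i$ has a constant first valid set $S$. There, the best $i$-th row of $U$ is the transpose of $\nu'_{i,S}/\delta'_S$. Moreover, for $\tau\ge0$, we have $\dist(p_i,\cone(V(\theta)))\le\tau$ if and only if
\begin{equation}\label{eq:thr}
\big|V_\Gamma(\theta)^\T\nu'_{i,S}-\delta'_S\,p_i^\T\big|^2-\tau^2(\delta'_S)^2\le0 .
\end{equation}
All these polynomials have degree $2^{O(k)}$. After clearing denominators, their coefficients have $2^{\poly(k/\epsilon)}\poly(L)$ bits.

\emph{The range of the cost.} Suppose $\opt>0$, and fix a cell of $\mathcal P_\Gamma$ inside $\Gamma$. Consider the pairs $(\theta,\tau)$ with $\theta$ in this cell and $\tau\ge0$ for which \eqref{eq:thr} holds for all $i$. Their projection onto the $\tau$-axis is a half-line whose endpoint is at least $(\opt/n)^{1/z}>0$. By Theorem~\ref{thm:bpr}, the endpoint is at least $2^{-\Lambda}$, for a computable integer $\Lambda=2^{\poly(k/\epsilon)}\poly(L)$. Every cone contains the origin, so $\cost(V)^{1/z}\le\sum_i|p_i|$. After increasing $\Lambda$, we conclude that if $\opt>0$, then $\cost(V(\theta))^{1/z}\in[2^{-\Lambda},2^\Lambda]$ for every $\theta$.

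\emph{The search.} The algorithm runs through all pairs $(B,N)$, all cells $\Gamma$ of $\mathcal P$, and all values $\mu\in\{0\}\cup\{2^{-\Lambda},2^{-\Lambda+1},\dots,2^\Lambda\}$. It adds to $\mathcal P_\Gamma$ the polynomials \eqref{eq:thr} for all $i$, all $S$, and all thresholds
\[
\tau=l\epsilon\mu/n,\qquad l=0,1,\dots,n/\epsilon .
\]
It then lists the cells of the enlarged family that lie inside $\Gamma$. The signs on such a cell determine, for each $i$, the least threshold $\tau_i$ that is at least $\dist(p_i,\cone(V(\theta)))$. A cell is discarded if there is no such threshold for some $i$. Otherwise its \emph{score} is $\sum_i\tau_i^z$, which bounds $\cost(V(\theta))$ from above throughout the cell. The algorithm selects a cell whose score is within a factor $1+\epsilon$ of the smallest score seen. It takes the algebraic point $\theta$ in that cell, and outputs $V_\Gamma(\theta)$ with the corresponding $U$.

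\emph{The guarantee.} By Theorem~\ref{thm:dimred}, for some pair and some $\theta^*$ the number $c=\cost(V(\theta^*))^{1/z}$ satisfies $c^z\le(1+\epsilon)^2\opt$. One of the values of $\mu$ satisfies $c\le\mu\le2c$; if $\opt=0$ it is $\mu=0$. For this $\mu$, the cell containing $\theta^*$ is not discarded, and each $\tau_i$ exceeds the true distance by at most $\epsilon\mu/n$. By the triangle inequality in $\ell_z$, its score is at most $(c+\epsilon\mu)^z\le(1+2\epsilon)^2c^z$. The output thus has cost at most $(1+\epsilon)^3(1+2\epsilon)^2\opt\le e^{7\epsilon}\opt$. Running the algorithm with $\epsilon/14$ in place of $\epsilon$ gives the stated bound.

\emph{The running time.} Each use of Theorem~\ref{thm:bpr} involves $2k^2$ variables and $2^{O(k)}(d+n^2/\epsilon)$ polynomials of degree $2^{O(k)}$. It takes time $2^{\poly(k/\epsilon)}(nd)^{O(k^2)}\poly(L)$. The same expression bounds the number of uses, because there are $n^{O(k)}2^{\poly(k/\epsilon)}$ pairs, $(2^kd)^{O(k^2)}$ cells $\Gamma$ per pair, and $2\Lambda+2$ values of $\mu$.
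\end{proof}

\section{Exact Nonnegative Matrix Factorization}

In this section we show that the exponent in Theorem~\ref{thm:alg} cannot be improved, even for instances where we only ask whether $\opt=0$. The reduction passes through the following problem, which has quadratically many unknowns in its dimensions.

\begin{definition}[Bilinear system]
A \emph{bilinear system} with parameters $(g,r,M)$ has two unknown matrices $X,Y\in[0,M]^{g\times r}$ and a list of constraints. Each constraint has one of the following forms, where $\lambda$ is a nonnegative rational vector and $\mu$ is a nonnegative rational.
\begin{itemize}
\item \emph{Covering}, on one column: $\langle\lambda,X_{\cdot j}\rangle\ge\mu$ or $\langle\lambda,Y_{\cdot j}\rangle\ge\mu$.
\item \emph{Packing}, on one row: $\langle\lambda,X_{i\cdot}\rangle\le\mu$ or $\langle\lambda,Y_{i\cdot}\rangle\le\mu$.
\item \emph{Product}: $\langle X_{i\cdot},Y_{i\cdot}\rangle\le\mu$.
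\end{itemize}
\end{definition}

\subsection{From Bilinear Systems to Nonnegative Rank}

We use the formulation of exact NMF as a search for a change of basis~\cite{Vav}. Zero entries force the change of basis to be block triangular, and the inverse of such a matrix supplies the products.

\begin{lemma}[Encoding a bilinear system with rank $2g+r$]\label{lem:embed}
Given a bilinear system with parameters $(g,r,M)$ and $s$ constraints, put $k=2g+r$. One can compute in polynomial time a rational matrix $A$ of rank $k$, with at most $k+s$ rows and at most $k+s$ columns, such that the system is feasible if and only if $A=UV$ for nonnegative $U,V$ of inner dimension $k$.
\end{lemma}
\begin{proof}
We split vectors in $\R^k$ into three blocks, of lengths $g$, $r$ and $g$. Let $\one$ denote an all-ones vector and $e_i$ a standard unit vector. Let $[\mu;\mu']_i\in\R^g$ have entry $\mu$ in position $i$ and $\mu'$ elsewhere. We set $A=BC$. The rows of $B$ are the following.
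\begin{itemize}
\item[(B0)] The $k$ standard unit vectors.
\item[(B1)] For each constraint $\langle\lambda,X_{\cdot j}\rangle\ge\mu$, the vector $(\lambda,\ -\mu e_j,\ \mu M\one)$.
\item[(B2)] For each constraint $\langle\lambda,Y_{i\cdot}\rangle\le\mu$, the vector $(0,\ \lambda,\ (\mu-M\|\lambda\|_1)e_i)$.
\end{itemize}
The columns of $C$ are the following.
\begin{itemize}
\item[(C0)] The $k$ vectors $(e_i,0,0)$, $(M\one,e_j,0)$ and $(rM^2\one,M\one,e_i)$, for $i\in[g]$ and $j\in[r]$.
\item[(C1)] For each constraint $\langle\lambda,X_{i\cdot}\rangle\le\mu$, the vector $([\mu;M\|\lambda\|_1]_i,\ \lambda,\ 0)$.
\item[(C2)] For each constraint $\langle\lambda,Y_{\cdot j}\rangle\ge\mu$, the vector $(rM^2\|\lambda\|_1\one,\ M\|\lambda\|_1\one-\mu e_j,\ \lambda)$.
\item[(C3)] For each constraint $\langle X_{i\cdot},Y_{i\cdot}\rangle\le\mu$, the vector $([\mu;rM^2]_i,\ M\one,\ e_i)$.
\end{itemize}
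Because of (B0) and (C0), the matrices $B$, $C$ and $A$ have rank $k$. If $A=UV$ with inner dimension $k$, then $U$ and $B$ have the same column space. So $U=BH$ and $V=H^{-1}C$ for an invertible $H$. Thus a nonnegative factorization of inner dimension $k$ exists if and only if some invertible $H$ satisfies
\begin{equation}\label{eq:H}
BH\ge0\quad\text{and}\quad H^{-1}C\ge0 .
\end{equation}

Let us evaluate these two matrices when
\begin{equation}\label{eq:form}
H=\begin{pmatrix}I_g&X&Z\\0&I_r&MJ-Y^\T\\0&0&I_g\end{pmatrix},
\end{equation}
where $J$ is the $r\times g$ all-ones matrix. The rows (B0) of $BH$ form $H$ itself. The other rows are
\begin{align*}
\text{(B1):}\quad&\big(\lambda,\ \ \lambda X-\mu e_j,\ \ \lambda Z+\mu Y_{\cdot j}^\T\big),\\
\text{(B2):}\quad&\big(0,\ \ \lambda,\ \ \lambda(MJ-Y^\T)+(\mu-M\|\lambda\|_1)e_i\big).
\end{align*}
The $j$-th entry of the middle block of (B1) is $\langle\lambda,X_{\cdot j}\rangle-\mu$. The $i$-th entry of the last block of (B2) is $\mu-\langle\lambda,Y_{i\cdot}\rangle$. Next, back substitution gives
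\[
H^{-1}(c_1,c_2,c_3)=(c_1-Xw-Zc_3,\ w,\ c_3),\qquad w=c_2-(MJ-Y^\T)c_3 .
\]
The columns of $H^{-1}C$ are therefore
\begin{align*}
\text{(C0):}\quad&(e_i,0,0),\quad(M\one-X_{\cdot j},\ e_j,\ 0),\quad(rM^2\one-XY_{i\cdot}^\T-Z_{\cdot i},\ Y_{i\cdot}^\T,\ e_i),\\
\text{(C1):}\quad&([\mu;M\|\lambda\|_1]_i-X\lambda,\ \lambda,\ 0),\\
\text{(C2):}\quad&(rM^2\|\lambda\|_1\one-Xw-Z\lambda,\ w,\ \lambda),\quad\text{where }w=Y^\T\lambda-\mu e_j,\\
\text{(C3):}\quad&([\mu;rM^2]_i-XY_{i\cdot}^\T-Z_{\cdot i},\ Y_{i\cdot}^\T,\ e_i).
\end{align*}

Suppose that $(X,Y)$ solves the system, and take $H$ as in \eqref{eq:form} with $Z=0$. Each of the vectors (B1), (B2), (C1), (C2) and (C3) just computed has one entry equal to the slack of its constraint, and this entry is nonnegative. Every other entry of $BH$ and $H^{-1}C$ is nonnegative because $X$ and $Y$ have entries in $[0,M]$. For the first block of (C2), note that $0\le w\le M\|\lambda\|_1\one$. So \eqref{eq:H} holds.

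Conversely, suppose that an invertible $H$ satisfies \eqref{eq:H}. By (B0), $H\ge0$. Each vector in (C0) is a nonnegative combination of columns of $H$, and no cancellation can occur. Hence, for each of these vectors, some column of $H$ has its support inside that of the vector, and is positive at the position of the vector's block $e_i$ or $e_j$. That position is then the last nonzero position of the column. These $k$ positions are distinct, so we have found all $k$ columns of $H$. Permuting the columns and scaling them by positive numbers preserves \eqref{eq:H}. We may thus assume that $H$ has the form \eqref{eq:form}, where we define $Y$ from the block in the second block row and third block column.

Now $H\ge0$ gives $X\ge0$, $Z\ge0$ and $Y\le M$ entrywise. The columns (C0) of $H^{-1}C$ give $X\le M$ and $Y\ge0$. The rows (B1) and (B2) and the columns (C1) and (C2) give the covering and packing constraints. The columns (C3) give $\langle X_{i\cdot},Y_{i\cdot}\rangle\le\mu-Z_{ii}\le\mu$. So $(X,Y)$ solves the system.
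\end{proof}

\subsection{From Subset Sum to Bilinear Systems}

We force an unknown to take a value from a finite list by comparing a parabola with its chords. Let $\phi(x)=\frac12(1-x)^2$. Then
\begin{equation}\label{eq:id}
xy+\phi(x)+\phi(y)=\tfrac12+\tfrac12(x+y-1)^2 .
\end{equation}
For $s\le s'$ in $[0,1]$, the chord of $\phi$ through $s$ and $s'$ (the tangent, if $s=s'$) is
\begin{equation}\label{eq:chord}
\ell_{s,s'}(x)=\frac{1-ss'}2-\Big(1-\frac{s+s'}2\Big)x=\phi(x)+\tfrac12(x-s)(s'-x).
\end{equation}
Call $s\le s'$ \emph{neighbors} in a finite set $S$ if both belong to $S$ and no member of $S$ lies strictly between them. We allow $s=s'$.

\begin{lemma}[Encoding $t^2$ choices in $O(t)$ rows and columns]\label{lem:sum}
Let $S_{ij}\subset[0,1]$, for $i,j\in[t]$, be nonempty sets of at most $N$ rationals each. Let $\tau\in[0,t^2]$ be rational, and let $r\ge t+4$. One can compute in polynomial time a bilinear system with parameters $(2t,r,t)$ and $O(t^2N)$ constraints that is feasible if and only if there are $s_{ij}\in S_{ij}$ with $\sum_{i,j}s_{ij}=\tau$.
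\end{lemma}
\begin{proof}
Throughout, $i$ and $j$ range over $[t]$, and $i'$ denotes $t+i$. Name the columns $t+1,\dots,t+4$ by $\alpha,\beta,\sigma,\sigma'$. Any further columns are unused. Impose on $X$ the constraints
\begin{itemize}
\item[(a)] $\min S_{ij}\le X_{ij}\le\max S_{ij}$;
\item[(b)] $X_{i'j}\ge\ell_{s,s'}(X_{ij})$ for all neighbors $s\le s'$ in $S_{ij}$;
\item[(c)] $X_{i'\alpha}+\sum_jX_{i'j}\le t$, \quad $X_{i'\alpha}+X_{i\alpha}\ge t$, \quad and \quad $X_{i\beta}\ge1$;
\item[(d)] $X_{i\sigma}+\sum_jX_{ij}\le t$ \quad and \quad $\sum_iX_{i\sigma}\ge t^2-\tau$.
\end{itemize}
Each of these is a packing constraint on a row or a covering constraint on a column. For (b), this holds because $\ell_{s,s'}$ has nonpositive slope and nonnegative constant term. Impose the same constraints on $Y$, with $S_{ij}$ replaced by $\{1-s:s\in S_{ij}\}$, with $\tau$ replaced by $t^2-\tau$, with $\alpha$ and $\beta$ exchanged, and with $\sigma$ replaced by $\sigma'$. Finally, impose
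\begin{itemize}
\item[(e)] $\langle X_{i\cdot},Y_{i\cdot}\rangle\le t/2$ for each $i\in[t]$.
\end{itemize}

Suppose that $s_{ij}\in S_{ij}$ sum to $\tau$. Put
\begin{gather*}
X_{ij}=s_{ij},\qquad X_{i'j}=\phi(s_{ij}),\qquad X_{i\alpha}=\sum_j\phi(s_{ij}),\\
X_{i'\alpha}=t-X_{i\alpha},\qquad X_{i\beta}=1,\qquad X_{i\sigma}=t-\sum_js_{ij},
\end{gather*}
and let the other entries of $X$ be zero. Define $Y$ in the same way from the numbers $1-s_{ij}$, with the renamed columns. All entries lie in $[0,t]$. Constraints (a), (c) and (d) clearly hold. Constraint (b) follows from \eqref{eq:chord}, as $s_{ij}$ never lies strictly between two neighbors. The columns $\sigma$ and $\sigma'$ contribute nothing to the inner product in (e). By \eqref{eq:id}, that inner product equals
\[
\sum_j\big(s_{ij}(1-s_{ij})+\phi(s_{ij})+\phi(1-s_{ij})\big)=t/2 .
\]

Conversely, let $(X,Y)$ be feasible. By (a), the entry $X_{ij}$ lies between two neighbors in $S_{ij}$. By (b) and \eqref{eq:chord}, we then have $X_{i'j}\ge\phi(X_{ij})$, with strict inequality unless $X_{ij}\in S_{ij}$. Likewise $Y_{i'j}\ge\phi(Y_{ij})$. From (c) we get
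\[
X_{i\alpha}\ge\sum_jX_{i'j},\qquad Y_{i\beta}\ge\sum_jY_{i'j},\qquad X_{i\beta}\ge1,\qquad Y_{i\alpha}\ge1 .
\]
All entries are nonnegative, so (e) and \eqref{eq:id} give
\[
\frac t2\ \ge\ \sum_j\big(X_{ij}Y_{ij}+X_{i'j}+Y_{i'j}\big)\ \ge\ \frac t2+\frac12\sum_j(X_{ij}+Y_{ij}-1)^2 .
\]
Equality must hold throughout. Hence $X_{ij}\in S_{ij}$ and $Y_{ij}=1-X_{ij}$ for all $i$ and $j$. Constraint (d) for $X$ gives $\sum_{i,j}X_{ij}\le\tau$. For $Y$ it gives $\sum_{i,j}(1-X_{ij})\le t^2-\tau$. So $\sum_{i,j}X_{ij}=\tau$.
\end{proof}

We finish by splitting a subset sum instance into groups, as in the lower bound of P\u{a}tra\c{s}cu and Williams~\cite{PW} on which~\cite{AGKM} also relies.

\begin{theorem}[The exponent $k^2$ is tight]\label{thm:lower}
Assume ETH. There is a constant $c>0$ such that, for every sufficiently large fixed $k$, no algorithm decides in time $O(L^{ck^2})$ whether a nonnegative rational matrix of rank $k$ has nonnegative rank $k$. In particular, for no function $f$ can the exact problem be solved in time $f(k)L^{o(k^2)}$. The same holds for approximating $\opt$ within any multiplicative factor.
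\end{theorem}
\begin{proof}
Let $c_0$ be as in Theorem~\ref{thm:ss}, and put $c=c_0/400$. Suppose that such an algorithm exists for some $k\ge9$. Put $t=\lfloor(k-4)/5\rfloor$ and $r=k-4t$. Then $t\ge k/13$ and $r\ge t+4$.

Take a subset sum instance with $m$ numbers of $O(m)$ bits, whose target is between zero and their total. Divide the numbers and the target by the total, and call the new target $\tau$. Split the numbers into $t^2$ groups of at most $\lceil m/t^2\rceil$ numbers each. Let $S_{ij}\subset[0,1]$ be the set of subset sums of group $(i,j)$, so that $|S_{ij}|\le2^{\lceil m/t^2\rceil}$. The instance is solvable exactly when $\tau$ is a sum of one member of each $S_{ij}$.

Apply Lemma~\ref{lem:sum} and then Lemma~\ref{lem:embed}. We obtain a matrix $A$ of rank $2(2t)+r=k$, which has a nonnegative factorization of inner dimension $k$ exactly when the instance is solvable. If $A$ has a negative entry, we answer no. Otherwise we run the assumed algorithm on $A$.

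Since $k$ is fixed, $A$ has $O(2^{m/t^2})$ rows and columns, and each entry has $\poly(m)$ bits. So $L\le2^{2m/t^2}\poly(m)$, and the algorithm takes time
\[
2^{2ck^2m/t^2}\poly(m)\le2^{338cm}\poly(m).
\]
Constructing $A$ takes time $2^{O(m/t^2)}\poly(m)$. When $k$ is large enough, the total is $O(2^{c_0m})$, contradicting Theorem~\ref{thm:ss}.

An algorithm with running time $f(k)L^{o(k^2)}$ runs in time $O(L^{ck^2})$ for every sufficiently large fixed $k$, so it is excluded as well. Finally, a multiplicative approximation of $\opt$ reveals whether $\opt=0$.
\end{proof}

\end{document}
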